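\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{pro}{Proposition}
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem*{dei}{Definition}

\newcommand{\J}{\mathcal{J}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Front}{\mathrm{Front}}
\newcommand{\Back}{\mathrm{Back}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\E}{\mathbb{E}}

\title{There is no finitely dependent or non-signaling Lov\'asz local lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The aim of this paper is to prove that the solutions promised by the Lov\'asz local lemma cannot, in general, be chosen in a finitely dependent way. It follows that no distributed quantum algorithm finds them in a bounded number of rounds.

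The local lemma of P. Erd\H{o}s and L. Lov\'asz \cite{EL} concerns bad events of probability at most $p$, defined on independent variables, each sharing variables with at most $d$ others. If $ep(d+1)\le 1$, then all of them can be avoided. Its basic test case is \emph{sinkless orientation}: orient the edges of a $\Delta$-regular graph so that every vertex has an outgoing edge. Here $p=2^{-\Delta}$ and $d=\Delta$. S. Brandt \emph{et al.} \cite{BFH} proved, by the method now called round elimination, that classical randomized algorithms need $\Omega(\log\log N)$ rounds for this problem on graphs with $N$ vertices. This is optimal by M. Ghaffari and H.-H. Su \cite{GS}. A Borel counterpart of the obstruction is due to A. Marks \cite{Marks}.

The output of a quantum algorithm running for $t$ rounds is \emph{non-signaling}: its law on a set of vertices depends only on the $t$-neighbourhood of that set (\emph{cf.} C. Gavoille, A. Kosowski and M. Markiewicz \cite{GKM}). This property gives quantum lower bounds for global problems such as approximate colouring \cite{CR}. The corresponding notion in probability is that of an invariant \emph{finitely dependent} process. Such processes are much stronger than classical local algorithms. A. Holroyd and T. Liggett \cite{HL} constructed finitely dependent proper colourings of $\mathbb{Z}$, and \'A. Tim\'ar \cite{Timar} did so on all graphs of bounded degree. A. Akbari \emph{et al.} \cite{Akbari} showed that every locally checkable problem of classical complexity $O(\log^* N)$ has a finitely dependent solution.

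It is natural to ask whether the same holds for the local lemma, and first of all for sinkless orientation. Round elimination cannot decide this, since its lower bounds can be beaten by quantum algorithms (\emph{cf.} A. Balliu \emph{et al.} \cite{Balliu}). As far as we know, no superconstant lower bound was available for either problem in the quantum, finitely dependent or non-signaling setting.

Our main result answers the question for every tree and every group of symmetries.

\begin{thmintro}[Fixed point criterion]
Let $G$ be a group of automorphisms of a locally finite tree $T$. The following statements are equivalent:
\begin{enumerate}
\item There is a $G$-invariant finitely dependent random orientation of $T$ which is almost surely sinkless.
\item There is a sinkless partial orientation of $T$ which is fixed by $G$.
\end{enumerate}
\end{thmintro}

Thus finite dependence solves the problem only when no randomness is needed. For the $\Delta$-regular tree $T_\Delta$ we deduce the following.

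\begin{thmintro}[Finitely dependent processes on regular trees]
Let $\Delta\ge 2$. There is no $\Aut(T_\Delta)$-invariant finitely dependent sinkless orientation or perfect matching of $T_\Delta$. The least number of colours in an $\Aut(T_\Delta)$-invariant finitely dependent proper colouring is $\Delta+1$ for the vertices and $2\Delta-1$ for the edges.
\end{thmintro}

The upper bounds here follow from \cite{Timar}; the lower bounds are ours. De Finetti's theorem then removes the independence hypothesis.

\begin{thmintro}[Non-signaling lower bound]
Fix $\Delta\ge2$ and $t\geq 0$. On the ball of radius $n$ in $T_\Delta$, the best success probability for sinkless orientation of a strategy which is non-signaling beyond distance $t$ tends to $0$ as $n\to\infty$.
\end{thmintro}

So sinkless orientation and the local lemma require $\omega(1)$ quantum rounds, even with unbounded messages and prior entanglement. The proof gives no explicit rate of growth.

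The difficulty is that a finitely dependent process need not be a local function of anything, and its minimal forbidden patterns may be arbitrarily large. We use only the set of its forbidden patterns of a special shape, which we call \emph{clauses}. This set is stable under a composition, which is the resolution rule of propositional logic \cite{Robinson}, and its minimal members are connected at a fixed scale $k$ (Section 1). We measure how weakly the two halves of a minimal member can be joined (Section 2). We then cut the minimal members at their weakest junctions, and prove that the pieces generate a larger set with the same two properties and the \emph{same} $k$ (Section 3). A maximal such set is therefore generated by single edges, and this gives the fixed point (Section 4). The choice of an extremal junction is akin to A. Bertrand's construction of synchronizing words \cite{Bertrand}. Sections 5 and 6 contain the applications.

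\section*{Conventions}

\subsection*{Trees and arrows}
All trees are locally finite. A tree $T$ is viewed as a metric space in which each edge has length $1$. An \emph{arrow} $a$ is an edge with a direction, from its tail to its head, and $\bar a$ is the opposite arrow. The midpoint $m(a)$ cuts $T$ into two open components. We write $\Front(a)$ for the one containing the head, and $\Back(a)=\Front(\bar a)$ for the other.

The position of an edge or of an arrow is always that of its midpoint. Thus $d(a,b)$ means $d(m(a),m(b))$. For a set $C$ of arrows and a part $U$ of $T$, the set $C\cap U$ consists of the arrows of $C$ whose midpoint lies in $U$.

\subsection*{Orientations}
A \emph{partial orientation} is a set of arrows containing no pair $\{a,\bar a\}$. It is an \emph{orientation} if it contains an arrow on every edge. It is \emph{sinkless} if every vertex is the tail of one of its arrows.

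\subsection*{Finite dependence}
A process indexed by edges or by vertices is \emph{$k$-dependent} if its restrictions to any two sets at distance greater than $k$ are independent. It is \emph{finitely dependent} if it is $k$-dependent for some integer $k\ge1$. It is \emph{$G$-invariant} if its law is. A process computed by a rule of bounded radius from a finitely dependent process and from independent coins is again finitely dependent.

\section{Clauses and ideals}

We isolate here the only properties of a finitely dependent orientation that we shall use. Until the end of Section 3, we fix a tree $T$, a group $G$ of automorphisms of $T$ and an integer $k\ge1$.

\subsection{Composition of clauses}

\begin{dei}[Clause]
A \emph{clause} is a finite set $C$ of arrows such that $b$ lies in $\Front(a)$ for all distinct $a,b\in C$.
\end{dei}

\textsc{Examples:} Every subset of a clause is a clause. For a vertex $v$, the set $\mathrm{St}(v)$ of the arrows with head $v$ is a clause.

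\begin{dei}[Composition]
Let $C_1$ and $C_2$ be clauses with $h\in C_1$ and $\bar h\in C_2$. Their \emph{composite along $h$} is
$$C_1\circ_h C_2=(C_1\setminus\{h\})\cup(C_2\setminus\{\bar h\}).$$
\end{dei}

The first part of this union lies in $\Front(h)$ and the second in $\Back(h)$.

\begin{lem}
The composite of two clauses is a clause.
\end{lem}

\begin{proof}
Let $a\in C_1\setminus\{h\}$ and $b\in C_2\setminus\{\bar h\}$. The connected set $\Back(h)\cup\{m(h)\}$ avoids $m(a)$ and contains the point $m(h)$ of $\Front(a)$. It is therefore contained in $\Front(a)$, so $b$ lies in $\Front(a)$. By symmetry, $a$ lies in $\Front(b)$.
\end{proof}

\subsection{Ideals}

\begin{dei}[Ideal]
An \emph{ideal} is a $G$-invariant set $\J$ of clauses with the following properties.
\begin{enumerate}
\item[(I1)] Every clause containing a member of $\J$ belongs to $\J$.
\item[(I2)] Every composite of two members of $\J$ belongs to $\J$.
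\item[(I3)] The empty clause does not belong to $\J$.
\item[(I4)] If $A\cup B\in\J$ and $d(a,b)>k$ for all $a\in A$ and $b\in B$, then $A\in \J$ or $B\in\J$.
\end{enumerate}
A \emph{minimal member} of $\J$ is a member which is minimal for inclusion.
\end{dei}

\begin{dei}[Connected clause]
A \emph{chain} is a finite sequence of arrows in which consecutive terms are at distance at most $k$. A clause is \emph{connected} if any two of its arrows are joined by a chain of its arrows.
\end{dei}

Every member of an ideal contains a minimal member. By (I3) and (I4), minimal members are non-empty and connected.

\begin{pro}\label{null}
Let $X$ be a $G$-invariant $k$-dependent random orientation of $T$. The set
$$\J(X)=\{C \textrm{ a clause} \ :\ \mathbb{P}(C\subset X)=0\}$$
is an ideal.
\end{pro}

\begin{proof}
Invariance, (I1) and (I3) are clear. An orientation contains $h$ or $\bar h$. So if it contains $C_1\circ_hC_2$, it contains $C_1$ or $C_2$, which gives (I2). In the situation of (I4), we have $\mathbb{P}(A\cup B\subset X)=\mathbb{P}(A\subset X)\,\mathbb{P}(B\subset X)$.
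\end{proof}

\begin{pro}\label{zorn}
Every ideal is contained in a maximal ideal.
\end{pro}

\begin{proof}
Each axiom involves only finitely many clauses at a time, and $k$ is fixed. The union of a non-empty totally ordered family of ideals is therefore an ideal, and Zorn's lemma applies.
\end{proof}

\section{Gates and profiles}

In this section we describe a clause near a point which cuts it in two. The point of the definitions is that composition can only move arrows away from the cut.

\subsection{Definitions}

\begin{dei}[Gate]
A \emph{gate} $z$ is a point of $T$ at distance $1/4$ from a vertex, together with a naming $\In(z)$, $\Out(z)$ of the two components of its complement. Exchanging the names gives the opposite gate $\bar z$. The \emph{depth} $\delta_z(a)$ of an arrow $a$ is the distance from $z$ to $m(a)$. The gate \emph{separates} a clause $C$ if $C$ meets both $\In(z)$ and $\Out(z)$.
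\end{dei}

Depths are odd multiples of $1/4$. We always have $d(a,b)\le\delta_z(a)+\delta_z(b)$, with equality when $a$ and $b$ lie on different sides of $z$. Every clause with at least two arrows is separated by some gate.

\begin{dei}[Window, profile and type]
The \emph{window} of a clause $C$ at a gate $z$ is
$$W_z(C)=\{a\in C\cap\In(z)\ :\ \delta_z(a)\le k\}.$$
Its \emph{profile} is the sequence
$$p_z(C)=(n_{1/4},\,n_{3/4},\,\ldots,\,n_{k-1/4})\in\mathbb{N}^{2k},$$
where $n_s$ is the number of arrows of depth $s$ in $W_z(C)$. The \emph{type} of $C$ at $z$ is the pair $(p_z(C),\,p_{\bar z}(C))$.
\end{dei}

We order profiles lexicographically, starting from the smallest depth. This is a well-ordering. Types are unchanged when an automorphism of $T$ is applied to both $C$ and $z$.

If $z$ separates a connected clause, then two of its arrows on different sides of $z$ are at distance at most $k$. Hence both profiles in its type are non-zero.

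\subsection{Comparison lemmas}

\begin{lem}[Comparison for subsets]\label{subset}
If $C\subset D$, then $p_z(C)\le p_z(D)$, and equality implies $W_z(C)=W_z(D)$.
\end{lem}

\begin{proof}
We have $W_z(C)\subset W_z(D)$, so the inequality holds in each coordinate. Equal profiles give windows of the same cardinality.
\end{proof}

\begin{lem}[Comparison for composites]\label{composite}
Let $D=C_1\circ_hC_2$, and let $z$ be a gate which separates $C_1$ and such that $h$ lies in $\In(z)$. Then:
\begin{enumerate}
\item $C_2\setminus\{\bar h\}$ lies in $\In(z)$, so that $D\cap\Out(z)=C_1\cap\Out(z)$;
\item $p_z(D)\le p_z(C_1)$, and equality implies $W_z(D)=W_z(C_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $b\in C_1\cap\Out(z)$. It lies in $\Front(h)$, and $z$ is an interior point of the segment from $m(h)$ to $m(b)$. Hence $z$ lies in $\Front(h)$. Every segment from $z$ to a point of $\Back(h)$ then passes through $m(h)$. So the arrows of $C_2\setminus\{\bar h\}$ lie in $\In(z)$ and have depth greater than $\delta_z(h)$. This proves (1).

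The set $D\cap\In(z)$ is thus obtained from $C_1\cap\In(z)$ by removing $h$ and adding strictly deeper arrows. If $\delta_z(h)>k$, the window does not change. Otherwise, the first coordinate of the profile to change is that of depth $\delta_z(h)$, and it decreases by one.
\end{proof}

\section{The trimming theorem}

This section is the heart of the paper. Throughout it, $\J$ is an ideal which has a minimal member with at least two arrows. We construct a strictly larger ideal.

\subsection{The weakest junction}

Let $\Theta$ be the set of the types of the minimal members of $\J$ at the gates which separate them. It is non-empty and stable under exchange of the two profiles. Order it by declaring $(p',q')\le(p,q)$ when $p'\le p$ and $q'\le q$. Since profiles are well-ordered, $\Theta$ has a minimal element: take $p$ as small as possible, and then $q$. The exchange of a minimal element is again minimal. We may therefore fix
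$$\textrm{a minimal element $(p,q)$ of $\Theta$ with $p\ge q$.}$$

Both $p$ and $q$ are non-zero. Let $s$ be the first depth at which $p$ is non-zero. As $p\ge q$, the profile $q$ vanishes at all depths smaller than $s$. So if a clause $C$ has type $(p,q)$ at $z$, then $z$ separates $C$ and
\begin{equation}\label{near}
\begin{array}{l}
W_z(C)\textrm{ contains an arrow of depth }s,\\
\textrm{every arrow of }C\cap\Out(z)\textrm{ has depth at least }s.
\end{array}
\end{equation}

\subsection{Trimmings and their cores}

\begin{dei}[Trimming]
A \emph{trimming} is a pair $(C,Z)$, where $C$ is a minimal member of $\J$ and $Z$ is a possibly empty set of gates, such that:
\begin{enumerate}
\item[(T1)] $C$ has type $(p,q)$ at every $z\in Z$;
\item[(T2)] $W_z(C)$ lies in $\In(z')$ for all $z,z'\in Z$.
\end{enumerate}
Its \emph{core} is the clause
$$R(C,Z)=C\cap\bigcap_{z\in Z}\In(z).$$
\end{dei}

\textsc{Remark:} Condition (T2) says that the core contains all the windows $W_z(C)$, $z\in Z$. We must allow several gates, because a composite inherits gates from both of its factors.

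\begin{pro}\label{connected}
The core of a trimming is non-empty and connected.
\end{pro}

\begin{proof}
Put $R=R(C,Z)$. If $Z$ is empty, then $R=C$. Otherwise $R$ contains a window, which is non-empty because $p\ne0$.

Two arrows of $R$ are joined by a chain $a_0,\ldots,a_r$ in $C$. Choose it with as few terms outside $R$ as possible, and suppose that it has such a term. There are then an index $i$ and a gate $z\in Z$ such that $a_i\in R$ and $a_{i+1}$ lies in $\Out(z)$. Let $j>i$ be the first index for which $a_j$ lies in $\In(z)$. It exists because $a_r\in R$.

Each of $a_i$ and $a_j$ lies in $\In(z)$ and is at distance at most $k$ from an arrow of $C\cap\Out(z)$. By \eqref{near}, both have depth at most $k-s$, so both belong to $W_z(C)\subset R$. Let $y\in W_z(C)\subset R$ be an arrow of depth $s$. Then $d(a_i,y)\le k$ and $d(y,a_j)\le k$. Replacing $a_{i+1},\ldots,a_{j-1}$ by $y$ gives a chain with fewer terms outside $R$, which is a contradiction.
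\end{proof}

\textsc{Remark:} This is where $p\geq q$ is used. Keeping the side which is nearer to the gate prevents the constant $k$ from growing.

\begin{pro}\label{cores}
Let $R_1=R(C_1,Z_1)$ and $R_2=R(C_2,Z_2)$ be cores of trimmings, with $h\in R_1$ and $\bar h\in R_2$. Then $R_1\circ_hR_2$ contains the core of a trimming.
\end{pro}

\begin{proof}
The clause $D=C_1\circ_hC_2$ belongs to $\J$ by (I2). Choose a minimal member $C$ of $\J$ contained in $D$. Let $Z$ be the set of the gates of $Z_1\cup Z_2$ which separate $C$. We show that $(C,Z)$ is the required trimming.

Lemma~\ref{composite} applies to every gate of $Z_1$ and, with the two factors exchanged, to every gate of $Z_2$. Its first part shows that $C_2\setminus\{\bar h\}$ lies in $\In(z)$ for $z\in Z_1$, and that $C_1\setminus\{h\}$ lies in $\In(z)$ for $z\in Z_2$. Consequently
\begin{equation}\label{inside}
D\cap\bigcap_{z\in Z_1\cup Z_2}\In(z)=R_1\circ_hR_2.
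\end{equation}

\emph{Condition} (T1). Let $z\in Z$, say $z\in Z_1$. The two comparison lemmas give
$$p_z(C)\le p_z(D)\le p_z(C_1)=p
\qquad\textrm{and}\qquad
p_{\bar z}(C)\le p_{\bar z}(D)=p_{\bar z}(C_1)=q.$$
The type of $C$ at $z$ belongs to $\Theta$. By the minimality of $(p,q)$, all these inequalities are equalities.

\emph{Condition} (T2). For the same gate $z$, the equality cases of the comparison lemmas give $W_z(C)=W_z(D)=W_z(C_1)$. This set is contained in $R_1$ and in $D$, hence in $R_1\setminus\{h\}$. By \eqref{inside}, it lies in $\In(z')$ for every $z'\in Z_1\cup Z_2$.

\emph{The core.} Let $z$ be a gate of $Z_1\cup Z_2$ which is not in $Z$, say $z\in Z_1$. Then $C$ lies on one side of $z$. If this side were $\Out(z)$, we would have
$$C\subset D\cap\Out(z)=C_1\cap\Out(z)\subset C_1\setminus\{h\},$$
contrary to the minimality of $C_1$. So $C$ lies in $\In(z)$. It follows that
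$$R(C,Z)=C\cap\bigcap_{z\in Z_1\cup Z_2}\In(z),$$
and this is contained in $R_1\circ_hR_2$ by \eqref{inside}.
\end{proof}

\subsection{The trimmed ideal}

\begin{thm}[Trimming theorem]\label{trimming}
The set $\J'$ of the clauses which contain the core of a trimming is an ideal, and it strictly contains $\J$.
\end{thm}

\begin{proof}
The group $G$ preserves $\J$ and preserves types, so it permutes the trimmings. Hence $\J'$ is $G$-invariant. Axiom (I1) holds by definition.

Axioms (I3) and (I4) follow from Proposition~\ref{connected}: a core is non-empty, and a connected subset of a union $A\cup B$ as in (I4) is contained in $A$ or in $B$.

For (I2), consider a composite $K_1\circ_hK_2$, where $K_i$ contains a core $R_i$. If $h\notin R_1$, the composite contains $R_1$. If $\bar h\notin R_2$, it contains $R_2$. In the remaining case it contains $R_1\circ_hR_2$, and Proposition~\ref{cores} applies.

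Taking $Z=\emptyset$ shows that $\J\subset\J'$. Finally, as $(p,q)\in\Theta$, some minimal member $C$ of $\J$ has type $(p,q)$ at some gate $z$. Then $(C,\{z\})$ is a trimming. Its core is a proper subset of $C$, so it belongs to $\J'$ and not to $\J$.
\end{proof}

\section{The fixed point criterion}

We can now describe the maximal ideals and prove the main theorem.

\begin{pro}\label{fixed}
Let $\J$ be an ideal. There is a partial orientation $Y$ of $T$, fixed by $G$, such that every member of $\J$ contains an arrow $a$ with $\bar a\in Y$.
\end{pro}

\begin{proof}
By Proposition~\ref{zorn}, we may assume that $\J$ is maximal. By Theorem~\ref{trimming}, each of its minimal members then consists of a single arrow. Put
$$Y=\{\bar a\ :\ \{a\}\in\J\}.$$
This set is $G$-invariant, and every member of $\J$ contains the opposite of one of its arrows. If $Y$ contained both $a$ and $\bar a$, the empty clause $\{a\}\circ_a\{\bar a\}$ would belong to $\J$, contrary to (I3). So $Y$ is a partial orientation.
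\end{proof}

\begin{thm}[Fixed point criterion]\label{criterion}
Let $G$ be a group of automorphisms of a locally finite tree $T$. The following statements are equivalent:
\begin{enumerate}
\item There is a $G$-invariant finitely dependent random orientation of $T$ which is almost surely sinkless.
\item There is a sinkless partial orientation of $T$ which is fixed by $G$.
\end{enumerate}
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$. Let $X$ be as in (1), and choose $k$ such that $X$ is $k$-dependent. The ideal $\J(X)$ of Proposition~\ref{null} contains $\mathrm{St}(v)$ for every vertex $v$. The partial orientation given by Proposition~\ref{fixed} therefore contains, for every $v$, an arrow with tail $v$.

$(2)\Rightarrow(1)$. Orient the remaining edges by independent fair coins.
\end{proof}

\section{Regular trees}

We apply the criterion to two subgroups of $\Aut(T_\Delta)$, where $\Delta\ge2$. The reductions to sinkless orientation are the classical ones, from \cite{BFH} and \cite{Marks} for vertex colourings and from Y.-J. Chang \emph{et al.} \cite{CHLPU} for edge colourings.

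\subsection{Selections}

Fix a proper colouring of the edges of $T_\Delta$ by $[\Delta]=\{1,\ldots,\Delta\}$. The group $\Gamma$ of the automorphisms which preserve it is the free product of $\Delta$ copies of $\mathbb{Z}/2$. It is countable, it is transitive on the vertices, and every edge is reversed by one of its elements.

\begin{dei}[Selection]
A \emph{selection} is a map $x$ from the vertices to $[\Delta]$. We say that $v$ \emph{selects} its incident edge of colour $x(v)$. The selection is \emph{valid} if no edge is selected by both of its ends.
\end{dei}

\textsc{Examples:} A proper vertex colouring by $[\Delta]$ is a valid selection. A sinkless orientation gives a valid selection: each vertex selects its outgoing edge of least colour.

\begin{pro}\label{selection}
No $\Gamma$-invariant finitely dependent random selection is almost surely valid.
\end{pro}

\begin{proof}
Suppose that there is one. Orient each selected edge away from the vertex which selects it, and orient the other edges by independent fair coins. The result is $\Gamma$-invariant, finitely dependent and sinkless. But $\Gamma$ reverses every edge, so the only partial orientation that it fixes is the empty one. This contradicts Theorem~\ref{criterion}.
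\end{proof}

\subsection{Splittings}

\begin{pro}\label{splitting}
There is no $\Aut(T_\Delta)$-invariant finitely dependent colouring of the edges in red and blue such that, almost surely, every vertex meets both colours.
\end{pro}

\begin{proof}
Call the two classes of the bipartition of $T_\Delta$ black and white, and let $G$ be the subgroup which preserves them. Given such a colouring, orient the red edges from black to white and the blue edges from white to black. The result is $G$-invariant, finitely dependent and sinkless.

The group $G$ is transitive on the edges. So a partial orientation fixed by $G$ is empty or has all its tails in one class, and it is not sinkless. This contradicts Theorem~\ref{criterion}.
\end{proof}

\begin{thm}[Finitely dependent processes on regular trees]
There is no $\Aut(T_\Delta)$-invariant finitely dependent sinkless orientation or perfect matching of $T_\Delta$. The least number of colours in an $\Aut(T_\Delta)$-invariant finitely dependent proper colouring is $\Delta+1$ for the vertices and $2\Delta-1$ for the edges.
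\end{thm}

\begin{proof}
Proposition~\ref{selection} excludes sinkless orientations and proper vertex colourings with $\Delta$ colours. Proposition~\ref{splitting} excludes perfect matchings: colour the matching red and the other edges blue. It also excludes proper edge colourings with $2\Delta-2$ colours: call $\Delta-1$ of the colours red and the others blue, and note that every vertex meets $\Delta$ distinct colours.

For the upper bounds we use the theorem of \cite{Timar}: every graph of bounded degree has a finitely dependent proper colouring with finitely many colours which is a factor of an i.i.d.\ process, and is hence invariant under all automorphisms. Take the colour classes in turn, and give each vertex the least positive integer not yet given to a neighbour. If the maximum degree is $D$, this rule of bounded radius uses at most $D+1$ colours. Apply it to $T_\Delta$ and to its line graph, which has degree $2\Delta-2$.
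\end{proof}

\section{Non-signaling strategies}

The output of a non-signaling strategy may use identifiers and may be correlated at all distances. We show that a good strategy nevertheless produces, in the limit, an invariant finitely dependent process.

\subsection{Definition}

Let $B_n$ be the ball of radius $n$ around a vertex of $T_\Delta$, with the edge colouring of Section 5. An \emph{identifier assignment} is a bijection $\iota$ from the vertices of $B_n$ to $\{1,\ldots,|B_n|\}$. For a set $S$ of vertices of a graph, $N_t(S)$ denotes the subgraph induced by the vertices at distance at most $t$ from $S$. A \emph{view isomorphism} from $S$ to $S'$ is an isomorphism $N_t(S)\to N_t(S')$ which sends $S$ onto $S'$ and preserves the edge colours and the degrees in the ambient graphs.

\begin{dei}[Non-signaling strategy]
A \emph{strategy} on $B_n$ assigns to each $\iota$ a probability law $P_\iota$ for the outputs of the vertices. It is \emph{non-signaling beyond distance $t$} if the following holds. Whenever a view isomorphism $\varphi$ from $S$ to $S'$ satisfies $\iota'\circ\varphi=\iota$ on $N_t(S)$, it carries the marginal of $P_\iota$ on $S$ to the marginal of $P_{\iota'}$ on $S'$.
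\end{dei}

A classical or quantum algorithm with $t$ rounds of communication defines such a strategy. This remains true if the processors know $n$ and share randomness or an entangled state prepared before the network is known \cite{GKM}.

In sinkless orientation, each vertex announces the directions of its edges. Success means that the announcements agree and that only leaves may be sinks. In the selection problem, each vertex outputs an element of $[\Delta]$. Success means that no edge between two non-leaves is selected by both of its ends. The \emph{success probability} is computed for a uniformly random $\iota$, so it bounds the worst-case success probability from above.

\subsection{Passage to the limit}

Let $F$ be the disjoint union of countably many copies of the edge-coloured tree $T_\Delta$. A selection on $F$ is a sequence $(x^1,x^2,\ldots)$ of selections on $T_\Delta$.

\begin{lem}\label{limit}
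Let $\varepsilon>0$. Suppose that, for infinitely many $n$, there is a strategy for the selection problem on $B_n$ which is non-signaling beyond distance $t$ and has success probability at least $\varepsilon$. Then there is a law $\mu$ on the selections on $F$ such that:
\begin{enumerate}
\item every view isomorphism between finite subsets $S$, $S'$ of $F$ carries the marginal of $\mu$ on $S$ to its marginal on $S'$;
\item with probability at least $\varepsilon$, all the $x^i$ are valid.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be a finite set of vertices of $F$. For large $n$, there is a view isomorphism $\psi$ from $S$ to a subset of $B_n$. Indeed, it suffices to move the parts of $S$ lying in the different copies, by elements of $\Gamma$, far from one another and from the leaves. Let $\mu_{n,S}$ be the law of the outputs at the vertices $\psi(v)$, $v\in S$, for a uniformly random $\iota$.

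The map $\iota\circ\psi$ is a uniformly random injection of $N_t(S)$ into the set of identifiers. By the non-signaling property, the conditional law of these outputs given this injection does not depend on $\psi$. Hence $\mu_{n,S}$ does not depend on $\psi$. It follows that the laws $\mu_{n,S}$ are compatible with restriction to subsets and with view isomorphisms in $F$.

By a diagonal argument, they converge for every $S$ along a subsequence. The limits are the marginals of a law $\mu$ satisfying (1). For each $S$, the $\mu$-probability that no edge with both ends in $S$ is selected twice is at least $\varepsilon$, because $\psi(S)$ contains no leaf. Letting $S$ increase to $F$ gives (2).
\end{proof}

By (1), the sequence $(x^i)$ is exchangeable under $\mu$. De Finetti's theorem \cite{HS} gives a random probability law $\nu$ on the selections on $T_\Delta$ such that, given $\nu$, the $x^i$ are independent with law $\nu$.

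\begin{lem}\label{finetti}
Almost surely, $\nu$ is $\Gamma$-invariant and $(2t+1)$-dependent.
\end{lem}

\begin{proof}
Let $E$ and $E'$ be events depending on finite sets of vertices $A$ and $A'$ at distance greater than $2t+1$. Then $N_t(A\cup A')$ is the disjoint union of $N_t(A)$ and $N_t(A')$, so a view isomorphism can move $A'$ to another copy of $T_\Delta$. By Lemma~\ref{limit}(1), the three numbers
\begin{align*}
\E\big[\nu(E\cap E')^2\big]&=\mu(x^1\in E\cap E',\ x^2\in E\cap E'),\\
\E\big[\nu(E\cap E')\nu(E)\nu(E')\big]&=\mu(x^1\in E\cap E',\ x^2\in E,\ x^3\in E'),\\
\E\big[\nu(E)^2\nu(E')^2\big]&=\mu(x^1\in E,\ x^2\in E,\ x^3\in E',\ x^4\in E')
\end{align*}
are equal. Therefore $\E\big[(\nu(E\cap E')-\nu(E)\nu(E'))^2\big]=0$.

Similarly, for $g\in\Gamma$, applying $g$ to one copy at a time gives
$$\E\big[\nu(E)^2\big]=\E\big[\nu(E)\nu(gE)\big]=\E\big[\nu(gE)^2\big],$$
so that $\nu(gE)=\nu(E)$ almost surely. There are only countably many $g$, $E$ and $E'$, and events depending on finite sets determine both invariance and independence.
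\end{proof}

\subsection{The lower bound}

\begin{thm}[Non-signaling lower bound]\label{lower}
Fix $\Delta\ge2$ and $t\ge0$. For sinkless orientation on $B_n$, the supremum of the success probabilities of the strategies which are non-signaling beyond distance $t$ tends to $0$ as $n\to\infty$. The same holds for proper vertex colouring with $\Delta$ colours.
\end{thm}

\begin{proof}
In both problems, each vertex can turn its own output into a selection as in Section 5, choosing colour $1$ if it announces no outgoing edge. This preserves success and the non-signaling property. So it is enough to treat the selection problem.

If the conclusion fails, Lemma~\ref{limit} applies for some $\varepsilon>0$. Given $\nu$, the probability that all the $x^i$ are valid is $1$ if $\nu$ is carried by the valid selections, and $0$ otherwise. Hence $\nu$ is carried by the valid selections with probability at least $\varepsilon$. By Lemma~\ref{finetti}, some such $\nu$ is $\Gamma$-invariant and finitely dependent. This contradicts Proposition~\ref{selection}.
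\end{proof}

\begin{cor}[The local lemma]
Let $d\ge2$. No non-signaling strategy of bounded locality, and in particular no quantum algorithm with a bounded number of rounds, solves with probability bounded away from $0$ all instances of the local lemma with dependency degree at most $d$ and $p\le2^{-d}$.
\end{cor}

\begin{proof}
Take $\Delta=d$. The variables are the directions of the edges of $B_n$, chosen by fair coins. The bad event at a vertex which is not a leaf is that it is a sink, and the bad event at a leaf is empty. Apply Theorem~\ref{lower}.
\end{proof}

\textsc{Remark:} For large $d$, these instances satisfy any prescribed polynomial criterion $p\le d^{-c}$. The threshold $2^{-d}$ is sharp. For bounded $d$ and $p<2^{-d}$, S. Brandt, C. Grunau and V. Rozho\v{n} \cite{BGR} give a classical algorithm with $O(\log^*N)$ rounds, so the locally checkable instances have finitely dependent solutions by \cite{Akbari}.

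\end{document}
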